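\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Roe}{\mathcal{R}}
\newcommand{\norm}[1]{{\left\| #1 \right\|}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newlist{thmenum}{enumerate}{2}
\setlist[thmenum,1]{label=\textnormal{(\alph*)}}

\title[Weak expectations for nonexact groupoids]{The weak expectation property for nonexact groupoids and uniform Roe algebras}
\author{Claude}
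\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	Lance showed that a discrete group is amenable if and only if its reduced $C^*$-algebra has the weak expectation property (WEP), and the same is true of exact \'{e}tale groupoids. We prove that it is false in general, even for group actions. First we show that every finite propagation operator on a random graph has only boundedly many outlying eigenvalues, however its coefficients are chosen. We then use these graphs to construct a finitely generated nonexact group whose uniform Roe algebra has the WEP. As an application, we obtain a free, minimal, nonamenable action on the Cantor set whose reduced crossed product has the WEP.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic problems in the theory of groupoids and Fell bundles is to decide which approximation properties of a $C^*$-algebra detect amenability of the underlying dynamics. For a discrete group $\Gamma$ the picture is very simple. Lance \cite{lance} proved that $\Gamma$ is amenable if and only if $C_r^*(\Gamma)$ is nuclear, and he showed that the much weaker \emph{weak expectation property} (WEP) already suffices. Zhao, Dong, and Tao \cite{ZDT} have recently added the local lifting property to this list.

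Under an exactness hypothesis, the WEP continues to force nuclearity in great generality. LaLonde \cite{lalonde} used the stabilization theorem to show that the reduced $C^*$-algebra of a Fell bundle is exact whenever the groupoid and the unit $C^*$-algebra are exact, and an exact $C^*$-algebra with the WEP is nuclear. For group actions, the relationship between amenability and equivariant forms of the WEP has been studied by Buss, Echterhoff, and Willett \cite{BEW} and by Bearden and Crann \cite{bearden-crann}. The natural test case beyond exactness is the uniform Roe algebra $C_u^*(\Gamma) \cong \ell^\infty(\Gamma) \rtimes_r \Gamma$. It is nuclear precisely when $\Gamma$ is exact \cite{ozawa}, and Sako \cite{sako} proved that nuclearity, exactness, and local reflexivity all coincide for uniform Roe algebras. As far as we know, it has not been decided whether the WEP is also equivalent to nuclearity, either for uniform Roe algebras or for \'{e}tale groupoids. (Hulanicki's characterization of amenability is known to fail for groupoids, by work of Willett \cite{willett-wcp}.)

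The purpose of this paper is to show that the answer is no. Our main result is Theorem \ref{thm:group}: \emph{there is a finitely generated group $\Gamma$ which is not exact, but for which $C_u^*(\Gamma)$ has the WEP}. We deduce in Theorem \ref{thm:cantor} that \emph{$\Gamma$ has a free minimal action on the Cantor set whose reduced crossed product has the WEP and is not nuclear}. Thus Lance's theorem fails for a minimal, principal transformation groupoid, and the WEP does not imply nuclearity for simple separable $C^*$-algebras with a Cartan subalgebra.

The main new ingredient is a spectral property of random graphs. The theorems of Friedman \cite{friedman} and Bordenave and Collins \cite{bordenave-collins} say that a \emph{fixed} polynomial in random permutation matrices has essentially the same norm as its counterpart on the covering tree, once the constant vectors are removed. A uniform Roe algebra contains operators whose coefficients are chosen after the graph, and these can have further outliers. We prove in Theorem \ref{thm:outliers} that the number of outliers is nevertheless bounded in terms of the propagation alone. It follows that the ideal responsible for the failure of exactness is nuclear. We handle the quotient using the completely contractive approximation property of trees, in the way that is familiar from the proof that $C_r^*(\F_2)$ is a quotient of a $C^*$-algebra with the WEP (see \cite{brown-ozawa,kirchberg}).

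The sections are arranged as follows. Section \ref{sec:prelim} contains background on the WEP and on graphs of large girth. We bound the number of outliers in Section \ref{sec:outliers}, and we construct weak expectations for the resulting graphs in Section \ref{sec:wep}. In Section \ref{sec:group} we pass from graphs to a group by means of Osajda's small cancellation labellings. The minimal action is constructed in Section \ref{sec:minimal}.

\section{Preliminaries}
\label{sec:prelim}

We collect here the facts about weak expectations and graphs that will be needed later. Our general reference for $C^*$-algebras is \cite{brown-ozawa}.

A unital $C^*$-algebra $A$ has the \emph{weak expectation property} if for some (equivalently, every) unital inclusion of $A$ into an injective von Neumann algebra $M$, the canonical map $A \to A^{**}$ extends to a unital completely positive (ucp) map $M \to A^{**}$. A nonunital algebra has the WEP if its unitization does. By a theorem of Kirchberg \cite{kirchberg}, $A$ has the WEP if and only if
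\begin{equation}
\label{eq:kirchberg}
	A \otimes_{\max} C^*(\F_\infty) = A \otimes_{\min} C^*(\F_\infty).
\end{equation}
The following permanence property is standard.

\begin{lem}
\label{lem:permanence}
	Suppose $\varphi_i : A \to A_i$ and $\psi_i : A_i \to A$ are completely positive contractions such that $\psi_i \circ \varphi_i \to \id_A$ pointwise in norm. If every $A_i$ has the WEP, then so does $A$. In particular, the WEP passes from a $C^*$-algebra $B$ to every corner of $M_k(B)$.
\end{lem}
\begin{proof}
	If $t \in A \odot C^*(\F_\infty)$, then
	\[
		\norm{(\psi_i \varphi_i \otimes \id)(t)}_{\max} \leq \norm{(\varphi_i \otimes \id)(t)}_{\max} = \norm{(\varphi_i \otimes \id)(t)}_{\min} \leq \norm{t}_{\min},
	\]
	and the left side converges to $\norm{t}_{\max}$. The last statement follows since \eqref{eq:kirchberg} clearly passes to matrix algebras.
\end{proof}

For comparison with our results, we record what happens in the exact case.

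\begin{prop}
\label{prop:exactcase}
	Let $\B$ be a separable saturated Fell bundle over a second countable locally compact Hausdorff groupoid $G$ with a Haar system. Suppose $G$ and the unit $C^*$-algebra of $\B$ are exact. If $C_r^*(G, \B)$ has the WEP, then it is nuclear.
\end{prop}
\begin{proof}
	The algebra $C_r^*(G, \B)$ is exact by \cite[Theorem 3.2]{lalonde}, and exact $C^*$-algebras with the WEP are nuclear \cite{brown-ozawa}.
\end{proof}

An operator $T$ on $\ell^2(Y)$, where $Y$ is a metric space, has \emph{propagation at most $R$} if its matrix entries $T(x,y)$ vanish whenever $d(x,y) > R$. For a finitely generated group $\Gamma$ with a word metric, $C_u^*(\Gamma)$ is the norm closure of the bounded operators of finite propagation on $\ell^2(\Gamma)$.

We give the vertex set of a connected graph its path metric. The \emph{girth} of a graph is the length of its shortest cycle. Until Section \ref{sec:group} all graphs have degrees at most $6$, and $b_R$ denotes the number of vertices in a ball of radius $R$ in the $6$-regular tree. We will often use the Schur test in the form
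\begin{equation}
\label{eq:schur}
	\norm{T} \leq b_R \sup_{x,y} \norm{T(x,y)},
\end{equation}
which holds when $T$ has propagation at most $R$, even if its entries are matrices.

Let $Y$ be a finite connected graph, and let $\pi : \tilde{Y} \to Y$ be its universal covering tree. If $T$ has propagation at most $R < \girth(Y)/2$, its \emph{lift} is the operator on $\ell^2(\tilde{Y})$ with entries
\[
	\tilde{T}(u,v) = \begin{cases} T(\pi(u), \pi(v)) & \text{if } d(u,v) \leq R, \\ 0 & \text{otherwise.} \end{cases}
\]
Lifting is linear and preserves adjoints. It also preserves products, as long as the sum of the propagations is less than $\girth(Y)/2$. Note that $|T(x,y)| \leq \|\tilde{T}\|$ for all $x$ and $y$. Lifts are used in this way in \cite{willett-yu}, together with the following well-known localization property of trees.

\begin{lem}
\label{lem:localize}
	Given $R \geq 1$ and $\varepsilon > 0$, there is an $r$ with the following property. If $V$ is a bounded operator of propagation at most $R$ on an infinite tree, with entries in $M_k(\C)$, then
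	\[
		\norm{V} \leq (1 + \varepsilon) \sup_w \norm{1_{B(w,r)} V 1_{B(w,r)}}.
	\]
\end{lem}
\begin{proof}
	Fix an end of the tree. Put $f_w(u) = r^{-1/2}$ if $w$ is one of the first $r$ vertices on the ray from $u$ to that end, and $f_w(u) = 0$ otherwise. Then $f_w$ is supported in $B(w,r)$ and $\sum_w f_w^2 = 1$, so $\norm{\sum_w f_w V f_w}$ is at most the supremum above. If $d(u,v) \leq R$, then $1 - R/r \leq \sum_w f_w(u) f_w(v) \leq 1$. Hence $\norm{V - \sum_w f_w V f_w} \leq (R b_R/r) \norm{V}$ by \eqref{eq:schur}, and it suffices to take $r$ large.
\end{proof}

\section{Outliers on random graphs}
\label{sec:outliers}

Throughout this section, $\sigma = (\sigma_1, \sigma_2, \sigma_3)$ is a triple of independent, uniformly distributed permutations of $[N] = \{1, \ldots, N\}$. We let $X_\sigma$ be the multigraph on $[N]$ with one edge $(x,i)$ joining $x$ to $\sigma_i(x)$ for each $x \in [N]$ and $i \in \{1,2,3\}$. An event holds \emph{with high probability} if its probability tends to $1$ as $N \to \infty$. Put
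\[
	\rho_N = \frac{\log N}{2 \log 6},
\]
and call a subgraph $Y \subseteq X_\sigma$ \emph{admissible} if it is connected and $\girth(Y) > \rho_N$. Distances in $Y$ always refer to its own path metric. We start with two standard estimates.

\begin{lem}
\label{lem:sparse}
	For each $\eta > 0$ there is a $\delta(\eta) > 0$ such that the following hold with high probability.
	\begin{thmenum}
		\item Every set $S \subseteq [N]$ with $|S| \leq \delta(\eta) N$ spans at most $(1 + \eta)|S|$ edges.
		\item There are fewer than $N$ cycles of length at most $\rho_N$ in $X_\sigma$.
	\end{thmenum}
\end{lem}
\begin{proof}
	Suppose $|S| = s$. The probability that $t$ given edges $(x,i)$ with $x \in S$ all satisfy $\sigma_i(x) \in S$ is at most $(s/N)^t$. There are at most $(3N/s)^s$ choices for $S$ and $8^s$ choices for the edges, so (a) fails with probability at most $\sum_{1 \leq s \leq \delta N} (24 (s/N)^\eta)^s$. If $24 \delta^\eta \leq 1/2$, this tends to $0$ by dominated convergence. The expected number of cycles of length $k$ is at most $6^k N^k (N-k)^{-k}$. The sum over $k \leq \rho_N$ is $O(\sqrt{N})$, so (b) follows from Markov's inequality.
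\end{proof}

Our first step is to show that outliers cannot live on small sets, because small sets are nearly forests.

\begin{lem}
\label{lem:smallsets}
	For each $\ell \geq 1$ there is a $\delta > 0$ such that the following holds with high probability. If $Y$ is admissible, $V \in B(\ell^2(Y))$ has propagation at most $\ell$, and $\|\tilde{V}\| \leq 1$, then $\norm{1_Z V} \leq 2$ for every $Z \subseteq Y$ with $|Z| \leq \delta N$.
\end{lem}
\begin{proof}
	Put $\eta = (2 \ell b_\ell)^{-1}$ and $\delta = \delta(\eta)/b_\ell$. Assume that Lemma \ref{lem:sparse}(a) holds and that $\rho_N > 1/\eta$. Let $S$ be the subgraph of $Y$ spanned by the $\ell$-neighborhood of $Z$. If a connected subgraph of $S$ with $v$ vertices and $a$ edges contains a cycle, then $a \geq v \geq 1/\eta$, so
	\[
		a - v + 1 \leq \eta v + 1 \leq 2 \eta a.
	\]
	Thus the cycle rank of any subgraph of $S$ is at most $2\eta$ times its number of edges.

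	Let $\alpha$ and $\beta$ be unit vectors, with $\alpha$ supported in $Z$. Give each edge $e$ of $S$ the weight $w(e) = \sum |\alpha(x)| |\beta(y)|$, where the sum is over the pairs with $d(x,y) \leq \ell$ whose geodesic contains $e$. The total weight is at most $\ell b_\ell$. Build a spanning forest of $S$ by going through the edges in order of decreasing weight and rejecting those that would close a cycle. For each $t \geq 0$, the number of rejected edges of weight greater than $t$ is the cycle rank of $\{e : w(e) > t\}$. Integrating over $t$, we see that the rejected edges have total weight at most $2 \eta \ell b_\ell = 1$.

	Let $V'$ be obtained from $V$ by keeping only the entries whose geodesics lie in the forest. Each component of the forest lifts to a subtree of $\tilde{Y}$, and the corresponding summand of $V'$ is the compression of $\tilde{V}$ to that subtree. Hence $\norm{V'} \leq 1$. Since the entries of $V$ have modulus at most $1$, we also have $|\ip{(V - V')\beta}{\alpha}| \leq 1$. Therefore $|\ip{V\beta}{\alpha}| \leq 2$.
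\end{proof}

Now fix $R \geq 1$. Let $\Lambda$ be the finite set of points of $(8 b_R)^{-1}(\Z + i\Z)$ in the closed unit disc. By a \emph{$d$-configuration} we mean a triple $(Y, T, \xi)$ in which:
\begin{itemize}
	\item $Y$ is an admissible subgraph of $X_\sigma$;
	\item $T$ is a self-adjoint operator on $\ell^2(Y)$ with propagation at most $R$, entries in $\Lambda$, and $\|\tilde{T}\| \leq 1$; and
	\item $\xi = \sqrt{N/d} \, (\xi_1, \ldots, \xi_d) \in \ell^2(Y, \C^d)$, where the $\xi_i$ are orthonormal eigenvectors of $T$ whose eigenvalues have modulus at least $3$.
\end{itemize}
With this normalization, $\norm{\xi}^2 = N$ and
\begin{equation}
\label{eq:isotropic}
	\sum_x |\ip{\xi(x)}{v}|^2 \leq \frac{N}{d} \norm{v}^2 \quad \text{for all } v \in \C^d.
\end{equation}
We intend to show that $d$-configurations do not exist when $d$ is large. The idea is that the values of $\xi$ on the two sides of an edge must often be correlated, and that this correlation survives when the edge is deleted. By \eqref{eq:isotropic}, we could then guess the missing endpoint up to $O(N/d)$ choices, which is too good for a random graph. This is in the spirit of the cavity method, and of the counting arguments that Backhausz and Szegedy \cite{backhausz-szegedy} applied to eigenvectors of adjacency matrices.

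Let $m \geq 1$, put $\ell = mR$, and assume $N$ is so large that $\rho_N > 10 \ell$. Given a configuration, we write $\xi[\alpha] = \sum_x \alpha(x) \xi(x)$ for $\alpha \in \ell^2(Y)$, and we set
\[
	M(x) = 1 + \sum_{d(x,y) \leq R} \norm{\xi(y)}^2, \qquad c_1 = 2(b_R + 1)^2.
\]
Note that $\sum_x M(x) \leq (1 + b_R) N$. If $e$ is an edge of $Y$ with endpoints $x$ and $x'$, we put $M_e = \min\{M(x), M(x')\}$ and $\tau_e = (c_1 M_e)^{1/2}$. We also let $H_e(x)$ be the ball of radius $\ell$ about $x$ in the graph obtained from $Y$ by deleting $e$, and we put $H_e = H_e(x) \cup H_e(x')$. The edge $e$ is said to be \emph{split} if
\begin{equation}
\label{eq:split}
	|\ip{\xi[\alpha]}{\xi[\beta]}| \leq \tau_e \bigl( \norm{\alpha} \norm{\xi[\beta]} + \norm{\xi[\alpha]} \norm{\beta} \bigr) + 2 \tau_e^2 \norm{\alpha} \norm{\beta}
\end{equation}
whenever $\alpha$ is supported in $H_e(x)$ and $\beta$ is supported in $H_e(x')$. Away from the unsplit edges, $T^m \xi$ cannot be exponentially large.

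\begin{lem}
\label{lem:growth}
	There is a constant $c_2$, depending only on $R$, with the following property. If $(Y, T, \xi)$ is a $d$-configuration and $Z$ is the set of vertices within distance $\ell$ of an endpoint of an unsplit edge, then
	\[
		\sum_{z \notin Z} \norm{(T^m \xi)(z)}^2 \leq c_2 m^2 N.
	\]
\end{lem}
\begin{proof}
	Fix $z \notin Z$, and view $B(z, \ell)$ as a tree rooted at $z$. For a vertex $y$ of this tree, let $k_y$ be the restriction of $T^m(z, \cdot)$ to the set consisting of $y$ and its descendants. Put
	\[
		\zeta_y = \xi[k_y], \qquad \omega_y = (c_1 M(y))^{1/2} \norm{k_y},
	\]
	so that $\zeta_z = (T^m \xi)(z)$. If $y'$ is a child of $y$, then applying \eqref{eq:split} to $k_{y'}$ and $k_y - k_{y'}$ gives
	\[
		|\ip{\zeta_{y'}}{\zeta_y - \zeta_{y'}}| \leq \omega_y \bigl( \norm{\zeta_y} + 2 \norm{\zeta_{y'}} \bigr) + 2 \omega_y^2.
	\]
	Now $\zeta_y = T^m(z,y) \xi(y) + \sum_{y'} \zeta_{y'}$, where the first term has norm at most $\omega_y$ and the sum runs over at most six children. Take the inner product with $\zeta_y$ and write $q_y^2 = \sum_{y'} \norm{\zeta_{y'}}^2$. We obtain
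	\[
		\norm{\zeta_y}^2 \leq 7 \omega_y \norm{\zeta_y} + q_y^2 + 2\sqrt{6} \, \omega_y q_y + 12 \omega_y^2 \leq 7 \omega_y \norm{\zeta_y} + (q_y + 4 \omega_y)^2,
	\]
	whence $\norm{\zeta_y} \leq q_y + 11 \omega_y$. We apply Minkowski's inequality on each of the $\ell + 1$ levels of the tree, and then the Cauchy--Schwarz inequality, to get
	\[
		\norm{\zeta_z}^2 \leq 121 (\ell + 1) \sum_y \omega_y^2.
	\]
	Summing over $z$ yields
	\begin{equation}
	\label{eq:summed}
		\sum_{z \notin Z} \norm{(T^m \xi)(z)}^2 \leq 121 (\ell + 1) c_1 \sum_y M(y) \sum_{(z,v)} |T^m(z,v)|^2,
	\end{equation}
	where the inner sum is over the pairs with $d(z,v) \leq \ell$ whose geodesic contains $y$.

	To estimate the inner sum, lift $y$ to a vertex $\tilde{y}$ of $\tilde{Y}$. The pairs with $z = y$ contribute at most $1$. The rest contribute the sum of the squared Hilbert--Schmidt norms of the operators $1_C \tilde{T}^m (1 - 1_C)$, where $C$ runs over the components of $\tilde{Y} \setminus \{\tilde{y}\}$. The commutator $[1_C, \tilde{T}]$ is supported on $B(\tilde{y}, R)$, so $[1_C, \tilde{T}^m]$ has rank at most $m b_R$. Thus each of these operators is a contraction of rank at most $m b_R$, and the inner sum is at most $1 + 6 m b_R$. The lemma now follows from \eqref{eq:summed}.
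\end{proof}

Next we show that unsplit edges are rare. Given $\theta \in (0,1)$, call a vertex $y$ \emph{heavy} if $\norm{\xi(y)}^2 > 1/\theta$, and call an edge $e$ \emph{bad} if it is not split and $H_e$ contains no heavy vertex.

\begin{lem}
\label{lem:counting}
	Given $m$ and $\theta$, there is a $d$ such that the following holds with high probability. In every $d$-configuration, any set $D$ of bad edges for which the sets $H_e$, $e \in D$, are pairwise disjoint satisfies $|D| < \theta N$.
\end{lem}
\begin{proof}
	Suppose $\sigma$ admits a $d$-configuration $(Y, T, \xi)$ and such a set $D$ with $|D| \geq \theta N$. We will show that $\sigma$ has a short description. The positive constants $\theta'$, $K_1$, and $K_2$ below depend only on $R$, $m$, and $\theta$. Vectors and operators on $Y$ are extended by zero to $[N]$.

	Let $T'$ be obtained from $T$ by deleting the entries whose geodesics contain an edge of $D$. Its lift is the direct sum of the compressions of $\tilde{T}$ to the subtrees that remain when the edges over $D$ are removed, so it is a contraction. Hence the diagonal entries of $(T')^{2k}$ are at most $1$ whenever $4kR \leq \rho_N$. Let $P$ be the spectral projection of $T'$ for the eigenvalues of modulus at least $2$. Taking traces, we find that
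	\begin{equation}
	\label{eq:rank}
		\rank P \leq 4^{-\lfloor \rho_N/(4R) \rfloor} N = o(N).
	\end{equation}
	If $T \xi_i = \mu_i \xi_i$, then $|\mu_i| \geq 3$, so $\norm{(1 - P) \xi_i} \leq \norm{(T' - \mu_i) \xi_i} = \norm{(T' - T) \xi_i}$. Moreover, $\norm{T' - T} \leq b_R$, and $T' - T$ is supported on vertices that lie within distance $R$ of both endpoints of an edge of $D$. Therefore
	\[
		\norm{\xi - P\xi}^2 \leq b_R^2 \sum_{e \in D} M_e.
	\]

	Consider the set of vectors in $(\operatorname{ran} P) \otimes \C^d$ that satisfy \eqref{eq:isotropic}. It contains $P \xi$, and it lies in the ball of radius $\sqrt{N}$. Fix a $\sqrt{\theta N}$-net $\mathcal{N}_P$ inside this set, depending only on $P$, $d$, and $\theta$, with at most $(1 + 2\theta^{-1/2})^{2d \rank P}$ elements. For fixed $d$, this is $\exp(o(N))$ by \eqref{eq:rank}. Choose $\xi' \in \mathcal{N}_P$ within $\sqrt{\theta N}$ of $P\xi$, and put $\nu = \xi - \xi'$. Since $\theta N \leq \sum_{e \in D} M_e$ and the sets $H_e$ are disjoint,
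	\[
		\sum_{e \in D} \norm{1_{H_e} \nu}^2 \leq \norm{\nu}^2 \leq (b_R + 1)^2 \sum_{e \in D} M_e = \frac{1}{2} \sum_{e \in D} \tau_e^2.
	\]
	Thus the edges with $\norm{1_{H_e} \nu} \leq \tau_e$ account for at least half of $\sum_{e \in D} M_e$. We have $1 \leq M_e \leq 1 + b_R/\theta$ for every bad edge, so there is a set $D_0 \subseteq D$ of exactly $j = \lceil \theta' N \rceil$ such edges, for a suitable constant $\theta'$.

	Let $e = (x,i) \in D_0$, and put $x' = \sigma_i(x)$. Since $e$ is not split, there are unit vectors $\alpha$ and $\beta$ that violate \eqref{eq:split}. Both $\nu[\alpha]$ and $\nu[\beta]$ have norm at most $\tau_e$, so
	\[
		|\ip{\xi'[\alpha]}{\xi'[\beta]}| \geq |\ip{\xi[\alpha]}{\xi[\beta]}| - \tau_e \bigl( \norm{\xi[\beta]} + \norm{\xi[\alpha]} \bigr) - \tau_e^2 > \tau_e^2 \geq 1.
	\]
	It follows that there are vertices $u \in H_e(x)$ and $u' \in H_e(x')$ with
	\begin{equation}
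	\label{eq:match}
		|\ip{\xi'(u)}{\xi'(u')}| \geq 1/b_\ell \quad \text{and} \quad \norm{\xi'(u)} \leq \theta^{-1/2} + \tau_e \leq K_1.
	\end{equation}
	No other edge of $D$ has an endpoint in $H_e$. Hence $u$ is within distance $\ell$ of $x$, and $x'$ is within distance $\ell$ of $u'$, in the graph $X_\sigma \setminus D$. Suppose we know this graph, the vector $\xi'$, and $x$. Then there are at most $b_\ell$ choices for $u$. For each of them, \eqref{eq:isotropic} and \eqref{eq:match} leave at most $b_\ell^2 K_1^2 N/d$ choices for $u'$, and then there are at most $b_\ell$ choices for $x'$. So $\sigma_i(x)$ belongs to a known set of size at most $K_2 N/d$.

	We can now count the possibilities for $\sigma$. Let $n_i$ and $j_i$ be the numbers of edges of the form $(x,i)$ in $D$ and $D_0$, respectively. We specify the following data in turn.
	\begin{itemize}
		\item The sets $D_0 \subseteq D \subseteq [N] \times \{1,2,3\}$. There are at most $27^N$ choices.
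		\item The values $\sigma_i(x)$ for $(x,i) \notin D$. There are $\prod_i N!/n_i!$ choices.
		\item The operator $T'$. It has entries in $\Lambda$ and propagation at most $R$ in the graph $X_\sigma \setminus D$, which is now known, so there are at most $|\Lambda|^{b_R N}$ choices. We only allow those for which \eqref{eq:rank} holds.
		\item The vector $\xi' \in \mathcal{N}_P$. There are $\exp(o(N))$ choices.
		\item The values $\sigma_i(x)$ for $(x,i) \in D_0$. There are at most $(K_2 N/d)^j$ choices.
		\item The remaining values of $\sigma$. There are $\prod_i (n_i - j_i)!$ choices.
	\end{itemize}
	Observe that $\prod_i (n_i - j_i)!/n_i! \leq \prod_i 1/j_i! \leq 3^j/j! \leq (9/j)^j$. Dividing by $(N!)^3$, we see that the triples $\sigma$ under consideration have total probability at most
	\[
		\bigl( 27 |\Lambda|^{b_R} \bigr)^N \exp(o(N)) \left( \frac{9 K_2}{\theta' d} \right)^{\lceil \theta' N \rceil}.
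	\]
	If $d$ is fixed and sufficiently large, this tends to $0$ as $N \to \infty$.
\end{proof}

\begin{prop}
\label{prop:outliers}
	For each $R \geq 1$ there is a $d$ such that the following holds with high probability. If $Y \subseteq X_\sigma$ is admissible and $T$ is a self-adjoint operator on $\ell^2(Y)$ with propagation at most $R$ and $\|\tilde{T}\| \leq 1$, then $T$ has fewer than $d$ eigenvalues of modulus at least $5$, counted with multiplicity.
\end{prop}
\begin{proof}
	Choose $m$ with $9^m > 4 + c_2 m^2$, and put $\ell = mR$. Take $\delta < 1$ from Lemma \ref{lem:smallsets}, put $\theta = \delta/(2 b_{3\ell + 2})$, and take $d$ from Lemma \ref{lem:counting}. Assume that the conclusions of both lemmas hold.

	Suppose $(Y, T, \xi)$ is a $d$-configuration. Let $D$ be a maximal set of bad edges for which the sets $H_e$ are disjoint. Then $|D| < \theta N$, and there are at most $\theta N$ heavy vertices. For every unsplit edge $e$, the set $H_e$ either contains a heavy vertex or meets $H_{e'}$ for some $e' \in D$. Thus the set $Z$ of Lemma \ref{lem:growth} is covered by at most $2 \theta N$ balls of radius $3\ell + 2$, so $|Z| \leq \delta N$. Lemmas \ref{lem:smallsets} and \ref{lem:growth} now give
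	\[
		9^m N \leq \norm{T^m \xi}^2 \leq \norm{1_Z T^m}^2 N + c_2 m^2 N \leq (4 + c_2 m^2) N,
	\]
	which is impossible. Hence there are no $d$-configurations.

	Finally, let $T$ be as in the statement. Round the real and imaginary parts of the entries of $\frac{3}{4} T$ toward zero, so that the entries lie in $\Lambda$. By \eqref{eq:schur}, this changes the operator and its lift by at most $\frac{1}{4}$ in norm. If $T$ had $d$ eigenvalues of modulus at least $5$, then the rounded operator would have $d$ eigenvalues of modulus at least $3$, and we would have a $d$-configuration.
\end{proof}

We can now produce the graphs that will be used in the rest of the paper.

\begin{thm}
\label{thm:outliers}
	There are finite connected graphs $Y_1, Y_2, \ldots$ and a positive integer $\kappa$ such that:
	\begin{thmenum}
		\item every vertex of $Y_n$ has degree between $3$ and $6$;
		\item $\girth(Y_n) \to \infty$ and $\diam(Y_n) \leq \kappa \girth(Y_n)$;
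		\item for each $R$ there is a $d$ such that if $\girth(Y_n) > 2R$, then every self-adjoint operator $T$ on $\ell^2(Y_n)$ with propagation at most $R$ and $\|\tilde{T}\| \leq 1$ has at most $d$ eigenvalues of modulus at least $5$.
	\end{thmenum}
\end{thm}
\begin{proof}
	Given $n$, choose $N$ with $\rho_N > n + 2$ and a triple $\sigma$ that satisfies Lemma \ref{lem:sparse} for $\eta = 1/4$ and Proposition \ref{prop:outliers} for all $R \leq n$. Delete an edge from every cycle of length at most $\rho_N$. More than $2N$ edges remain, so if we repeatedly delete vertices of degree at most $2$, we are left with a nonempty graph. Let $Y_n$ be one of its components. Then $Y_n$ is admissible and (a) holds. Condition (c) holds for $n \geq R$, and we can enlarge $d$ to take care of the finitely many other graphs.

	It remains to bound the diameter. Put $\delta = \delta(1/4)$. Let $S$ be a ball in $Y_n$, and let $S'$ be the concentric ball whose radius is larger by one. Then $S'$ spans at least $\frac{3}{2}|S|$ edges, so $|S'| \geq \frac{6}{5}|S|$ as long as $|S'| \leq \delta N$. Hence every ball of radius $r = \lceil \log N/\log(6/5) \rceil$ has more than $\delta N$ vertices. There can be at most $1/\delta$ disjoint balls of this radius, so $\diam(Y_n) \leq (2r + 1)/\delta = O(\rho_N)$.
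\end{proof}

\section{Weak expectations for graphs of large girth}
\label{sec:wep}

Let $(Y_n)$ be the sequence from Theorem \ref{thm:outliers}. Since a group will contain infinitely many copies of each graph, we work with the injective von Neumann algebra
\[
	\mathcal{M} = \prod_{n, j \geq 1} B(\ell^2(Y_n)).
\]
We say that $T = (T_{n,j}) \in \mathcal{M}$ has \emph{finite propagation} if the propagations of its coordinates are uniformly bounded, and we let $\Roe \subseteq \mathcal{M}$ be the norm closure of the set of such elements. Our aim in this section is to show that $\Roe$ has the WEP.

Let $\mathcal{Q}$ be the quotient of $\prod_{n,j} B(\ell^2(\tilde{Y}_n))$ by the ideal of families $(V_{n,j})$ for which $\sup_j \norm{V_{n,j}} \to 0$ as $n \to \infty$. If $T$ has finite propagation, then $\tilde{T}_{n,j}$ is defined for all large $n$, and these lifts determine an element $q(T) \in \mathcal{Q}$. When $\girth(Y_n) > 4r$, the covering map carries each ball of radius $r$ isometrically onto a ball of $Y_n$. Thus Lemma \ref{lem:localize} shows that, given the propagation of $T$ and $\varepsilon > 0$, there is an $r$ with
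\begin{equation}
\label{eq:qbound}
	\norm{q(T)} \leq (1 + \varepsilon) \limsup_{n \to \infty} \, \sup_{j,x} \norm{1_{B(x,r)} T_{n,j} 1_{B(x,r)}}.
\end{equation}
The same is true for matrices of finite propagation elements. In particular, $\norm{q(T)} \leq \norm{T}$, so $q$ extends to a unital $*$-homomorphism $\Roe \to \mathcal{Q}$. Let $J$ be its kernel, and identify $\Roe/J$ with $q(\Roe)$. The ideal $J$ is the counterpart of the ideal of ghost operators in \cite{willett-yu}.

\begin{prop}
\label{prop:ghosts}
	The ideal $J$ is nuclear.
\end{prop}
\begin{proof}
	Let $a \in J$ be positive, let $\varepsilon > 0$, and choose a self-adjoint $T$ of finite propagation with $\norm{a - T} < \varepsilon$. Then $\norm{q(T)} < \varepsilon$, so $\sup_j \|\tilde{T}_{n,j}\| \leq \varepsilon$ for all large $n$. By Theorem \ref{thm:outliers}(c), the number of eigenvalues of $T_{n,j}$ of modulus at least $5\varepsilon$ is uniformly bounded for these $n$. The remaining values of $n$ involve only finitely many graphs. Hence the coordinates of $(a - 6\varepsilon)_+$ have uniformly bounded rank.

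	Now suppose $b \in J$ is positive and all its coordinates have rank at most $d$. Then $\overline{bJb}$ embeds into a product of copies of $M_d(\C)$, so it is subhomogeneous and therefore nuclear. These subalgebras form a directed family, since the set of such elements $b$ is closed under addition. Their union is dense in $J$ by the previous paragraph, so $J$ is nuclear.
\end{proof}

To deal with the quotient, we use a theorem of De Canni\`{e}re and Haagerup \cite{decanniere-haagerup}; see also \cite[Section 12.3]{brown-ozawa}. It provides finitely supported functions $\varphi_k$ on $\{0, 1, 2, \ldots\}$, converging pointwise to $1$, such that the kernels $\varphi_k(d(u,v))$ define completely contractive Schur multipliers on the $6$-regular tree. The same then holds on each of its subtrees.

\begin{prop}
\label{prop:quotient}
	There is a ucp map $\mathcal{M} \to (\Roe/J)^{**}$ that extends the quotient map $q : \Roe \to \Roe/J$.
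\end{prop}
\begin{proof}
	For $T \in \mathcal{M}$, let $\varphi_k \cdot T$ be the family with entries $\varphi_k(d(x,y)) T_{n,j}(x,y)$. It is bounded by \eqref{eq:schur}, and it has finite propagation, so we may define
	\[
		\Phi_k : \mathcal{M} \to \Roe/J, \qquad \Phi_k(T) = q(\varphi_k \cdot T).
	\]
	For fixed $r$ and large $n$, every ball of radius $r$ in $Y_n$ is isometric to a subtree of the $6$-regular tree. The compression of $\varphi_k \cdot T$ to such a ball therefore has norm at most $\norm{T}$, and likewise for matrices over $\mathcal{M}$. It follows from \eqref{eq:qbound} that $\Phi_k$ is completely contractive.

	If $T$ has finite propagation, then $\varphi_k \cdot T \to T$ in norm by \eqref{eq:schur}. Thus any point-weak$^*$ cluster point $\Phi : \mathcal{M} \to (\Roe/J)^{**}$ of the sequence $(\Phi_k)$ agrees with $q$ on $\Roe$. In particular, $\Phi$ is a unital complete contraction, so it is completely positive.
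\end{proof}

\begin{thm}
\label{thm:graphs}
	The $C^*$-algebra $\Roe$ has the WEP.
\end{thm}
\begin{proof}
	We have $\Roe^{**} = J^{**} \oplus (\Roe/J)^{**}$. The von Neumann algebra $J^{**}$ is injective by Proposition \ref{prop:ghosts}, so the canonical map $\Roe \to J^{**}$ extends to a ucp map on $\mathcal{M}$. Its direct sum with the map from Proposition \ref{prop:quotient} is a ucp extension of the inclusion $\Roe \to \Roe^{**}$.
\end{proof}

\section{A nonexact group}
\label{sec:group}

We now place the graphs $Y_n$ inside a group. Put $\lambda = 1/100$. Osajda \cite{osajda} showed that a sequence of finite connected graphs of bounded degree satisfying Theorem \ref{thm:outliers}(b) admits, after passing to a subsequence, a \emph{$C'(\lambda)$-labelling} over a finite set $S$. This means that the oriented edges are labelled by elements of $S \cup S^{-1}$, with opposite orientations carrying inverse labels, in such a way that nonbacktracking paths spell reduced words, and no word spelled by a nonbacktracking path of length at least $\lambda \girth(Y_n)$ in $Y_n$ is spelled by any other path in $\bigsqcup_k Y_k$. We add one unused letter to $S$ and define
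\[
	\Gamma = \bigl\langle S \bigm| \text{the words spelled by closed paths in the graphs } Y_n \bigr\rangle.
\]
Because of the extra letter, $\Gamma$ is a free product $\Gamma_0 * \Z$. A \emph{relator} is the image $\Theta$ of a label-preserving map from some $Y_n$ into the Cayley graph of $\Gamma$, and we write $g(\Theta) = \girth(Y_n)$. Note that every vertex lies in a relator. We will use three facts from graphical small cancellation theory.
\begin{enumerate}[label=(G\arabic*)]
	\item Each of these maps is an isometric embedding with convex image \cite{gruber-sisto}. In particular, a geodesic meets a relator in a single subpath, which has length at most $\kappa g(\Theta)$.
	\item A geodesic contained in two distinct relators $\Theta$ and $\Theta'$ has length less than $\lambda \min\{g(\Theta), g(\Theta')\}$. This is immediate from the definition of the labelling.
	\item Every simple closed path in the Cayley graph bounds a disc diagram in which the boundary of each face is mapped onto a simple cycle in some relator $\Theta$, and every interior arc of that face has length less than $\lambda g(\Theta)$ \cite{gruber}. Here an \emph{arc} is a maximal path whose inner vertices have degree two.
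\end{enumerate}

Our plan is to cut $\Gamma$ into pieces, each of which lies near a single relator. The approach is modeled on Sledd's bound for the dimension of classical small cancellation groups \cite{sledd}. Fix a spanning tree of the Cayley graph in which the path $\gamma_x$ from the identity to $x$ is a geodesic for every $x \in \Gamma$, and parametrize $\gamma_x$ by $[0, |x|]$. The following lemma extracts what we need from Strebel's analysis of geodesic triangles \cite{strebel}.

\begin{lem}
\label{lem:ladder}
	Suppose $d(x,y) \leq R$, and put $R_1 = (6\kappa + 1)R$. For some $k \geq 0$ there are relators $\Theta_1, \ldots, \Theta_k$ and integers $s_0 < \cdots < s_k$ and $s_0' < \cdots < s_k'$ such that:
	\begin{thmenum}
		\item $s_0 = s_0'$, and $\gamma_x$ agrees with $\gamma_y$ on $[0, s_0]$;
		\item the paths $\gamma_x[s_{j-1}, s_j]$ and $\gamma_y[s_{j-1}', s_j']$ lie in $\Theta_j$, and each has length at least $g(\Theta_j)/4$;
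		\item $|s_j - s_j'| < \frac{1}{4} \min\{g(\Theta_j), g(\Theta_{j+1})\}$ for $0 < j < k$;
		\item $s_k \geq |x| - R_1$ and $s_k' \geq |y| - R_1$.
	\end{thmenum}
\end{lem}
\begin{proof}
	Let $p = \gamma_x(s_0)$ be the last common vertex of $\gamma_x$ and $\gamma_y$. On a geodesic from $x$ to $y$, let $x'$ be the last vertex that lies in $\gamma_x[s_0, |x|]$, and let $y'$ be the first vertex from $x'$ onward that lies in $\gamma_y[s_0, |y|]$. If $x'$ or $y'$ equals $p$, we can take $k = 0$. Otherwise we have a simple geodesic triangle with corners $p$, $x'$, and $y'$. Call its sides $\alpha \subseteq \gamma_x$, $\beta \subseteq \gamma_y$, and $\tau$, where $\tau$ has length at most $R$. Fill it with a diagram $\Delta$ as in (G3).

	We claim that each face has at most seven interior arcs, and that the edges it shares with any one side are consecutive. This is clear if there is only one face. Otherwise, let $e(\Pi)$ and $i(\Pi)$ be the numbers of exterior and interior arcs of a face $\Pi$. Then $i(\Pi) \geq e(\Pi)$, and Euler's formula gives
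	\[
		\sum_\Pi \bigl( 6 - 2e(\Pi) - i(\Pi) \bigr) = 6 + 2 \sum_{\deg v \geq 3} (\deg v - 3) \geq 6.
	\]
	A face with $e(\Pi) \geq 2$ contributes at most $0$ to the left side. If $e(\Pi) = 0$, or if $e(\Pi) = 1$ and the exterior arc lies in one side, then the interior arcs make up at least half of $\partial \Pi$, so $i(\Pi) > 50$. Each remaining face has a corner inside its unique exterior arc. There are at most three such faces, and each contributes at most $3$. Hence every face contributes at least $-3$. It follows that $e(\Pi) \geq 1$ and $i(\Pi) \leq 7$ for every face, and that a face with only one exterior arc has a corner inside that arc.

	Next, define a \emph{gap} of $\Pi$ to be a component of the complement in $\partial \Delta$ of the exterior arcs of $\Pi$. Suppose some gap contains no corner, and choose a minimal such gap $I$. An edge of $I$ belongs to a face $\Pi'$, all of whose exterior arcs lie in the closure of $I$ by planarity. If $e(\Pi') = 1$, then $I$ contains a corner, and otherwise $I$ properly contains a gap of $\Pi'$. Both are impossible. Thus every gap contains a corner, which proves the claim.

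	Let $\Pi$ be a face whose relator has girth $g$, and write $|\Pi \cap \alpha|$ for the number of edges that it shares with $\alpha$. These edges form a geodesic, so $|\Pi \cap \alpha| \leq |\partial \Pi|/2$, and similarly for $\beta$. Since $|\partial \Pi| \geq g$, we conclude that
	\[
		\min \bigl\{ |\Pi \cap \alpha|, |\Pi \cap \beta| \bigr\} \geq \bigl( \tfrac{1}{2} - 7\lambda \bigr) g - |\Pi \cap \tau|.
	\]
	Say that $\Pi$ is \emph{crossing} if the left side is at least $g/4$. A face that is not crossing must share an edge with $\tau$ and have $g \leq 6R$. Its image therefore lies within distance $R_1$ of both $x$ and $y$.

	By planarity, the crossing faces $\Pi_1, \ldots, \Pi_k$ occur in the same order along $\alpha$ and $\beta$, starting from $p$. A curve through $\Pi_k$ from $\alpha$ to $\beta$ separates $p$ from $\tau$, so every face on the same side as $p$ is crossing. Thus the $\Pi_j$ tile initial segments of $\alpha$ and $\beta$, and there are no faces between $\Pi_j$ and $\Pi_{j+1}$. Let $\Theta_j$ be the relator of $\Pi_j$, and let $s_j$ and $s_j'$ mark the ends of its edges on $\alpha$ and $\beta$. Then (a) and (b) hold. For $0 < j < k$, the vertices $\gamma_x(s_j)$ and $\gamma_y(s_j')$ are joined by at most seven arcs common to $\Pi_j$ and $\Pi_{j+1}$, which gives (c). Finally, $\gamma_x(s_k)$ either equals $x'$ or lies on a face that is not crossing, and similarly for $\gamma_y(s_k')$. This gives (d).
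\end{proof}

\begin{prop}
\label{prop:partition}
	For each integer $R \geq 1$ there are a constant $L$ and a partition of $\Gamma$ such that each part lies in the $L$-neighborhood of a relator, and every set of diameter at most $R$ meets at most $14$ parts.
\end{prop}
\begin{proof}
	Put $W = (10\kappa + 2) R_1$, and divide $\Gamma$ into the annuli $\{x : iW \leq |x| < (i+1)W\}$. The annulus with $i = 0$ will be a single part. For $i \geq 1$, put $t = (i-1)W$ and assign a \emph{tag} to each element $y$ of the $i$th annulus as follows. If there is a relator $\Theta$ that contains $\gamma_y(t)$ and meets $\gamma_y$ in a path of length at least $g(\Theta)/4$, choose one such relator as the tag. Otherwise the tag is the vertex $\gamma_y(t)$. We partition the annulus according to tags. Each part then lies in the $2W$-neighborhood of a relator. A set of diameter at most $R$ meets at most two annuli, so it suffices to fix $x$ in the $i$th annulus and show that the elements $y$ of this annulus with $d(x,y) \leq R$ have at most seven tags.

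	By a \emph{segment} we mean an interval $I(\Theta) = \{s : \gamma_x(s) \in \Theta\}$ of length at least $g(\Theta)/8$. By (G2), the segments of two distinct relators overlap in less than $8\lambda$ times the length of either one. So no segment contains another, and if we list them from left to right, only consecutive ones can meet. Define the \emph{depth} of a segment to be $0$ if it contains $t$, and at most $h + 1$ if it meets a segment of depth at most $h$. There are at most six segments of depth at most $2$. We will show that the tag of $y$ is either $\gamma_x(t)$ or the relator of one of these segments.

	Apply Lemma \ref{lem:ladder} to $x$ and $y$, and write $I_j' = [s_{j-1}', s_j']$. Note that $t < s_k$ and $t < s_k'$. Each $I(\Theta_j)$ is a segment, and it meets $I(\Theta_{j+1})$ when $j < k$. Moreover,
	\begin{equation}
	\label{eq:depth}
		\text{if } t \in I_j', \text{ then } I(\Theta_j) \text{ has depth at most } 1.
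	\end{equation}
	Indeed, if $t < s_{j-1}$, then $j \geq 2$, and parts (b) and (c) of the lemma give $t \geq s_{j-1}' > s_{j-2}$. If $t > s_j$, then $j < k$ and $t \leq s_j' < s_{j+1}$.

	If the tag of $y$ is a vertex, then $t$ lies in none of the intervals $I_j'$. Hence $t \leq s_0$, and the tag is $\gamma_x(t)$. Assume now that the tag is a relator $\Theta$, and put $I' = \{s : \gamma_y(s) \in \Theta\}$. This interval contains $t$, and (G2) shows that it contains $I_j'$ if and only if $\Theta_j = \Theta$.

	Suppose first that $\Theta = \Theta_j$ for some $j$, and choose $j$ so that $I_j'$ is as close to $t$ as possible. Then either $t$ lies in $I_j'$ or a neighboring interval $I_{j \pm 1}'$, or else $t \leq s_0$. In the first case $I(\Theta)$ has depth at most $2$ by \eqref{eq:depth}, and in the second case it contains $t$.

	Suppose instead that $\Theta$ is none of the $\Theta_j$. Then $I'$ contains no $I_j'$, so it overlaps $[s_0', s_k']$ in length at most $2 \lambda g(\Theta)$. If $I'$ meets $[s_k', |y|]$, then $\kappa g(\Theta) \geq s_k' - t \geq W - R_1$, so this last overlap has length at most $R_1 \leq g(\Theta)/10$. Therefore $I' \cap [0, s_0]$ has length at least
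	\[
		\bigl( \tfrac{1}{4} - 2\lambda - \tfrac{1}{10} \bigr) g(\Theta) \geq g(\Theta)/8,
	\]
	and $I(\Theta)$ is a segment. If $t \leq s_0$, this segment contains $t$. Otherwise $I'$ contains $[s_0, t]$, so $t \in I_1'$ and $I(\Theta)$ meets $I(\Theta_1)$ at $s_0$. Again its depth is at most $2$.
\end{proof}

We can now prove the main result. The partition of unity in the proof is the usual one from permanence results for property A, as in \cite{dadarlat-guentner}.

\begin{thm}
\label{thm:group}
	The finitely generated group $\Gamma$ is not exact, and its uniform Roe algebra $C_u^*(\Gamma) \cong \ell^\infty(\Gamma) \rtimes_r \Gamma$ has the WEP.
\end{thm}
\begin{proof}
	A coarse disjoint union of finite connected graphs with bounded degrees, minimum degree at least $3$, and girth tending to infinity does not have property A \cite{willett-girth}. By (G1), $\Gamma$ does not have property A either, so it is not exact \cite{ozawa}.

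	Fix $R$, and let $(U_\iota)$ be the partition from Proposition \ref{prop:partition}. Define
	\[
		h_\iota(x) = \max\{0, 1 - 2d(x, U_\iota)/R\}.
	\]
	The vector $h(x) = (h_\iota(x))_\iota$ has $\ell^2$-norm at least $1$, and at most $14$ of its entries are nonzero. Hence the unit vectors $f(x) = h(x)/\norm{h(x)}$ satisfy
	\begin{equation}
	\label{eq:lipschitz}
		\norm{f(x) - f(y)} \leq \norm{h(x) - h(y)} \leq 11 \, d(x,y)/R.
	\end{equation}
	Let $V_\iota$ be the support of the coordinate function $f_\iota$. Let $A_R \subseteq \prod_\iota B(\ell^2(V_\iota))$ be the closure of the set of bounded families with uniformly bounded propagation, where distances are measured in $\Gamma$.

	Each $V_\iota$ lies in the $(L + R)$-neighborhood of a relator $\Theta_\iota$. For $x \in V_\iota$, choose a nearest point $\bar{x} \in \Theta_\iota$. Then $x \mapsto (\bar{x}, \bar{x}^{-1} x)$ is an injection of $V_\iota$ into $\Theta_\iota \times B$, where $B$ is the ball of radius $L + R$ about the identity. By (G1), the distance between $\bar{x}$ and $\bar{y}$ in the graph $\Theta_\iota$ differs from $d(x,y)$ by at most $2(L + R)$. These injections therefore identify $A_R$ with a corner of $M_{|B|}(\Roe)$. Thus $A_R$ has the WEP by Theorem \ref{thm:graphs} and Lemma \ref{lem:permanence}.

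	Now define ucp maps $\varphi_R : C_u^*(\Gamma) \to A_R$ and $\psi_R : A_R \to C_u^*(\Gamma)$ by
	\[
		\varphi_R(T) = (1_{V_\iota} T 1_{V_\iota})_\iota, \qquad \psi_R\bigl( (T_\iota)_\iota \bigr) = \sum_\iota f_\iota T_\iota f_\iota,
	\]
	where the sum converges strongly. The entries of $\psi_R(\varphi_R(T))$ are $\ip{f(x)}{f(y)} T(x,y)$. It follows from \eqref{eq:lipschitz} and the Schur test that $\psi_R(\varphi_R(T)) \to T$ as $R \to \infty$ whenever $T$ has finite propagation, and hence for all $T \in C_u^*(\Gamma)$. Lemma \ref{lem:permanence} now shows that $C_u^*(\Gamma)$ has the WEP.
\end{proof}

\section{An Application to Minimal Actions}
\label{sec:minimal}

The groupoid $\beta\Gamma \rtimes \Gamma$ behind Theorem \ref{thm:group} is neither minimal nor second countable. We finish by removing both defects with the help of the Furstenberg boundary $\partial_F \Gamma$. This is an extremally disconnected, minimal, compact $\Gamma$-space, and $C(\partial_F \Gamma)$ is injective with respect to equivariant ucp maps \cite{kalantar-kennedy}. The action on $\partial_F \Gamma$ is free if and only if $C_r^*(\Gamma)$ is simple \cite{BKKO,kalantar-kennedy}.

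\begin{prop}
\label{prop:boundary}
	The action of $\Gamma$ on $\partial_F \Gamma$ is free, and $C(\partial_F \Gamma) \rtimes_r \Gamma$ has the WEP.
\end{prop}
\begin{proof}
	Since $\Gamma = \Gamma_0 * \Z$ with $\Gamma_0$ nontrivial, $C_r^*(\Gamma)$ is simple by a theorem of Paschke and Salinas \cite{paschke-salinas}. Hence the action is free. Evaluation along an orbit gives an equivariant embedding $C(\partial_F \Gamma) \to \ell^\infty(\Gamma)$, which has an equivariant ucp left inverse by injectivity. Equivariant ucp maps induce ucp maps between reduced crossed products, so the identity map of $C(\partial_F \Gamma) \rtimes_r \Gamma$ factors through $\ell^\infty(\Gamma) \rtimes_r \Gamma$. Now apply Theorem \ref{thm:group} and Lemma \ref{lem:permanence}.
\end{proof}

\begin{thm}
\label{thm:cantor}
	There is a free, minimal, nonamenable action of the finitely generated group $\Gamma$ on the Cantor set $X$ such that $C(X) \rtimes_r \Gamma$ has the WEP. This crossed product is simple and separable, and it is neither nuclear nor exact.
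\end{thm}
\begin{proof}
	Write $A = C(\partial_F \Gamma) \rtimes_r \Gamma$ and $C = C^*(\F_\infty)$. Each countable $\Gamma$-invariant Boolean algebra $\mathcal{E}$ of clopen subsets of $\partial_F \Gamma$ determines a metrizable quotient $X_{\mathcal{E}}$ of $\partial_F \Gamma$ and a separable subalgebra $A_{\mathcal{E}} = C(X_{\mathcal{E}}) \rtimes_r \Gamma$ of $A$. These subalgebras form a directed family with dense union. Since maximal tensor products commute with inductive limits, Proposition \ref{prop:boundary} and \eqref{eq:kirchberg} give
	\[
		\inf_{\mathcal{E}' \supseteq \mathcal{E}} \norm{t}_{A_{\mathcal{E}'} \otimes_{\max} C} = \norm{t}_{A \otimes_{\max} C} = \norm{t}_{\min}
	\]
	for all $t \in A_{\mathcal{E}} \odot C$. Any countable family of the Boolean algebras $\mathcal{E}'$ has an upper bound, and $A_{\mathcal{E}} \odot C$ is separable in the projective norm. Hence there is a single $\mathcal{E}'$ at which the infimum is attained for every $t$.

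	By freeness and compactness, for each $g \in \Gamma \setminus \{1\}$ there is a finite clopen partition of $\partial_F \Gamma$ whose members are disjoint from their translates by $g$. Choose $\mathcal{E}_1$ to contain all of these partitions. Obtain $\mathcal{E}_{n+1}$ from $\mathcal{E}_n$ as in the previous paragraph, and put $\mathcal{E} = \bigcup_n \mathcal{E}_n$ and $X = X_{\mathcal{E}}$. The maximal and minimal norms of $A_{\mathcal{E}} \odot C$ agree on each $A_{\mathcal{E}_n} \odot C$, so they are equal. Thus $C(X) \rtimes_r \Gamma$ has the WEP.

	The action on $X$ is free by the choice of $\mathcal{E}_1$, and it is minimal because $X$ is a quotient of $\partial_F \Gamma$. So the crossed product is simple. The space $X$ is infinite, compact, metrizable, and totally disconnected, and minimality rules out isolated points, so $X$ is a Cantor set. Finally, $C(X) \rtimes_r \Gamma$ contains the nonexact algebra $C_r^*(\Gamma)$. It is therefore neither exact nor nuclear, and the action is not amenable.
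\end{proof}

\begin{rem}
	The groupoid $G = X \rtimes \Gamma$ is second countable, Hausdorff, \'{e}tale, and principal. Being minimal, it is also inner exact. The trivial line bundle over $G$ therefore shows that exactness cannot be weakened to inner exactness in Proposition \ref{prop:exactcase}, even when the unit $C^*$-algebra is commutative.
\end{rem}

\end{document}
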